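\documentclass[12pt,centertags,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[a4paper,width=16.5cm,top=3cm,bottom=3cm]{geometry}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\oL}{\mathcal{L}}
\newcommand{\oU}{\mathcal{U}}
\newcommand{\oN}{\mathcal{N}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\rank}{\mathop{\mathrm{rank}}}

\title[Asymptotically maximal hypersurfaces]{Asymptotically maximal hypersurfaces\\ in real projective manifolds}
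\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a projective manifold of dimension $n$, defined over $\R$ and having a real point, and let $\oL$ be a real ample line bundle on $X$. We prove that the Smith--Thom inequality is asymptotically sharp in the linear systems $|\oL^d|$. For every large $d$, there is a smooth real hypersurface whose real and complex loci have the same total Betti number up to $O(d^{n-1})$. This error term is optimal in general. The result extends to complete intersections, and the topology of the hypersurfaces can be distributed according to any probability measure on the real locus of $X$. On the way, we show that B\'ezout's bound is attained by real points in all large degrees.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

%%%%%%%%%%%%%%%%%%

\section{Introduction and main results}\label{s:intro}

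In 1876, Harnack \cite{harnack} proved that a smooth real plane curve of degree $d$ has at most $(d-1)(d-2)/2+1$ connected components, and that this number is reached in every degree. In higher dimension, his bound is replaced by the Smith--Thom inequality \cite{thom,DK}. If $Z$ is a complex projective manifold defined over $\R$, with real locus $\R Z$, then
\begin{equation}\label{e:smith}
b_*(\R Z)\leq b_*(Z),
\end{equation}
where $b_*=\sum_j b_j$ is the sum of the Betti numbers with coefficients in $\Z/2$. One calls $Z$ \textit{maximal} if equality holds. A sequence $Z_d$ is \textit{asymptotically maximal} if $b_*(\R Z_d)/b_*(Z_d)$ tends to $1$. Whether \eqref{e:smith} is sharp in a given family is one of the basic questions surrounding Hilbert's sixteenth problem.

\smallskip

Viro \cite{viro} constructed maximal surfaces of every degree in $\P^3$. Itenberg--Viro \cite{IV} obtained asymptotically maximal hypersurfaces in $\P^n$ for all $n$, and Bertrand \cite{bertrand} extended this to hypersurfaces and complete intersections in toric varieties. The last two works use patchworking, and so depend on the toric structure of the ambient space.

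For a general ambient variety, progress has come from probability. Gayet--Welschinger \cite{GW} proved that maximal curves in a real surface are exponentially rare, and Ancona \cite{ancona-rare} proved the same for maximal hypersurfaces in any dimension. In the other direction, Ancona \cite{ancona-exist} showed that a real variety of dimension $n$ with real points contains hypersurfaces of degree $d$ with $b_*(\R Z_d)\geq \varepsilon d^n$ for some $\varepsilon>0$. He also treated complete intersections; see \cite{LS} for further uses of the method. This gives the right order of growth but not the right constant. To our knowledge, the existence of asymptotically maximal hypersurfaces in a general real variety has remained open, even for curves in surfaces.

\medskip

The purpose of this article is to solve this problem. We first fix the setting.

Let $X$ be a connected complex projective manifold of dimension $n\geq 1$ with a \textit{real structure}, i.e.\ an anti-holomorphic involution $c$. We always assume that the set $\R X$ of fixed points of $c$ is non-empty. A holomorphic line bundle $\oL$ is \textit{real} if it is equipped with an anti-holomorphic involution which lifts $c$ and is anti-linear on the fibers. This gives a conjugation $s\mapsto \overline s$ on $H^0(X,\oL)$, whose fixed points are the \textit{real sections}. A \textit{smooth real complete intersection of type $(\oL_1,\ldots,\oL_r)$} is the zero set of a section $(s_1,\ldots,s_r)$ of $\oL_1\oplus\cdots\oplus\oL_r$ which vanishes transversally and has real components $s_i$. When $r=1$, we speak of a smooth real hypersurface in $|\oL_1|$.

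\begin{theorem}\label{t:main-1}
Let $\oL_1,\ldots,\oL_r$ be real ample line bundles on $X$, with $1\leq r\leq n$. There is a constant $C>0$ such that, whenever $d_1,\ldots,d_r$ are all large enough, $X$ contains a smooth real complete intersection $Z$ of type $(\oL_1^{d_1},\ldots,\oL_r^{d_r})$ with
$$b_*(\R Z)\geq \Big(1-\frac{C}{\min_i d_i}\Big)\, b_*(Z).$$
In particular, if $\oL$ is a real ample line bundle and $v:=\int_X c_1(\oL)^n$, there are smooth real hypersurfaces $Z_d\in|\oL^d|$ such that both $b_*(\R Z_d)$ and $b_*(Z_d)$ equal $vd^n+O(d^{n-1})$.
\end{theorem}

The error term cannot be improved in this generality. For all $1\leq r<n$, Proposition \ref{p:example} gives a manifold $X$ in which every smooth real complete intersection of type $(\oL^d,\ldots,\oL^d)$, with $d$ large, misses the bound \eqref{e:smith} by at least a positive constant times $d^{n-1}$. In particular, maximal hypersurfaces of large degree need not exist.

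\smallskip

The second theorem controls the location of the topology and the individual Betti numbers. For a manifold $M$, not necessarily compact, let $\beta_*(M)$ be the rank of the intersection form on $H_*(M,\Z/2)$. When $M$ is an open subset of $\R Z$, this number measures the part of $b_*(\R Z)$ carried by $M$; see Section \ref{s:betti}.

\begin{theorem}\label{t:main-2}
Let $\oL$ be a real ample line bundle on $X$ and $v:=\int_X c_1(\oL)^n$.
\begin{enumerate}
\item For every probability measure $\mu$ on $\R X$, there is an asymptotically maximal sequence of smooth real hypersurfaces $Z_d\in|\oL^d|$ such that
$$\lim_{d\to\infty}\frac{\beta_*(Z_d\cap U)}{vd^n}=\mu(U)$$
for every open set $U\subset\R X$ whose boundary has $\mu$-measure zero.
\item There are an integer $k\geq1$ and a constant $C>0$ with the following property. For every smooth real hypersurface $V\subset\P^n$ of degree $m$ and every $d\geq k(m+1)$, there is a smooth real hypersurface $Z\in|\oL^d|$ such that
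$$b_j(\R Z)\geq vk^n\, b_j(\R V)-Cm^{n-1}\quad\text{for all } j.$$
\end{enumerate}
\end{theorem}

By (1), almost all of the topology can be placed in an arbitrarily small ball. By (2), any asymptotic lower bound for a Betti number of hypersurfaces of $\P^n$, such as those of \cite{arnal,bihan,IV}, holds in $X$ with $d^n$ replaced by $vd^n$.

Both theorems rest on the next one, which shows that in codimension $n$ there is no error at all. A family of sections of line bundles is \textit{in general position} if each of its subfamilies vanishes transversally. In particular, no $n+1$ of its members have a common zero.

\begin{theorem}\label{t:main-3}
Let $\oL_1,\ldots,\oL_N$ be real ample line bundles on $X$, with $N\geq n$. Whenever $k_1,\ldots,k_N$ are all large enough, there are real sections $\sigma_j$ of $\oL_j^{k_j}$, in general position, such that all the common zeros of any $n$ of them are real.
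\end{theorem}

The starting point of the proof is an idea from the work of Dinh--Ghosh--Wu \cite{DGW} on the hole event. They need sections of a line bundle on a compact Riemann surface of genus $g$ whose zeros avoid a given open set and approximate a given measure. All zeros but $g$ can be prescribed, and the remaining ones may fall in the hole. In \cite[Lemma 5.7]{DGW}, they remove this obstruction by dividing the error in the Jacobian among many groups of $g$ points, each of which then moves only slightly. We apply this idea to a real curve, taking as the hole the set of all non-real points. Without control of the distribution, the existence of totally real divisors of large degree on a real curve is due to Scheiderer \cite{scheiderer}; see also Monnier \cite{monnier}.

To pass to higher dimension, we choose the sections one after the other, each of very large degree and with only real zeros on all the curves cut out by the previous ones. The resulting degrees are very unbalanced. We reach arbitrary large degrees by multiplying nearby copies of these sections. Finally, near each intersection point we insert a rescaled product of the hypersurfaces of \cite{IV}. There are exactly enough such points to exhaust the Smith--Thom bound. This rescaling is in the spirit of Viro's patchworking and of its version for complete intersections \cite{bertrand,sturmfels}, but it is elementary and needs no torus action on $X$.

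\medskip

\noindent\textbf{Organization.} Section \ref{s:betti} collects the facts on Betti numbers that we need and builds the model polynomials. Section \ref{s:curve} contains the Abel--Jacobi argument on real curves. Theorem \ref{t:main-3} is proved in Section \ref{s:arrangement}, and Theorems \ref{t:main-1} and \ref{t:main-2} in Section \ref{s:proof}. The examples showing that the error term is optimal are in Section \ref{s:example}.

\medskip

\noindent\textbf{Notations:} Homology and cohomology have coefficients in $\Z/2$. Manifolds have no boundary unless we say so. The cardinality of a finite set $S$ is $\#S$, and a finite subset of a curve is identified with the sum of its points. The letter $C$ and the symbol $O(\cdot)$ involve constants which may change from line to line. They may depend on $X$, the line bundles and other fixed data, but never on the degrees $d$, $d_i$, $m$, $m_i$.

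%%%%%%%%%%%%%%%%%%

\section{Betti numbers of complete intersections}\label{s:betti}

\subsection{The complex locus}

We will often use the following two standard facts.

\smallskip

\noindent\textbf{(B)} Given a family of sections in general position and a real very ample line bundle $\oL$, the real sections of $\oL$ which can be added to the family while keeping it in general position are dense among all real sections. Indeed, by Bertini's theorem the bad sections lie in a proper algebraic subset of $H^0(X,\oL)$, and the real sections are a real form of this space. By iteration, any finite family of real sections of very ample line bundles can be approximated by real families in general position.

\smallskip

\noindent\textbf{(P)} Suppose that $n$ real sections vanish transversally and have only real common zeros. Then any nearby real sections have the same property, with exactly one common zero near each original one. This follows from the implicit function theorem and the compactness of $X$. The new zeros are fixed by $c$ because they are locally unique.

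\smallskip

Fix ample line bundles $\oL_1,\ldots,\oL_r$ with $r\leq n$. Let $\oN$ be the set of $r$-tuples $\bn=(n_1,\ldots,n_r)$ of positive integers with sum $n$. For $\bd=(d_1,\ldots,d_r)$, put $d_{\min}:=\min_i d_i$, $\bd^\bn:=\prod_i d_i^{n_i}$ and
$$v_\bn:=\int_X\prod_i c_1(\oL_i)^{n_i}\geq 1,\qquad \Lambda(\bd):=\sum_{\bn\in\oN}v_\bn\,\bd^\bn.$$

\begin{lemma}\label{l:complex}
Let $Z$ be the zero set of a section of $\oL_1^{d_1}\oplus\cdots\oplus\oL_r^{d_r}$ which vanishes transversally. Then $Z$ is connected if $r<n$, and both $b_*(Z)$ and $(-1)^{n-r}\chi(Z)$ are equal to $\Lambda(\bd)\big(1+O(1/d_{\min})\big)$.
\end{lemma}

\begin{proof}
By the Lefschetz theorem, $b_j(Z)=b_j(X)$ for $j<n-r$. This gives the connectedness. Together with Poincar\'e duality, it also gives $b_*(Z)=(-1)^{n-r}\chi(Z)+O(1)$. Write $h_i:=c_1(\oL_i)$. The adjunction formula yields
$$\chi(Z)=\int_X c(TX)\prod_{i}\frac{d_ih_i}{1+d_ih_i}=\sum_{\bp}(-1)^{|\bp|-r}\,\bd^{\bp}\int_X c_{n-|\bp|}(TX)\prod_i h_i^{p_i},$$
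where $\bp$ runs over the $r$-tuples of positive integers with sum $|\bp|\leq n$. The terms with $|\bp|=n$ add up to $(-1)^{n-r}\Lambda(\bd)$. The other terms, and the constant $1$, are $O(\Lambda(\bd)/d_{\min})$.
\end{proof}

\subsection{Interior Betti numbers}

Let $M$ be a manifold of pure dimension $e$. We denote by $\beta_j(M)$ the rank of the intersection pairing
$$H_j(M)\times H_{e-j}(M)\longrightarrow\Z/2,$$
so that $\beta_*(M)=\sum_j\beta_j(M)$. Thus $\beta_j(M)\geq b$ if and only if there are classes $\alpha_1,\ldots,\alpha_b\in H_j(M)$ and $\alpha'_1,\ldots,\alpha'_b\in H_{e-j}(M)$ whose intersection matrix is the identity. We call these \textit{dual systems}. If $M$ is compact, Poincar\'e duality gives $\beta_j(M)=b_j(M)$.

\begin{lemma}\label{l:beta}
The following properties hold.
\begin{enumerate}
\item If $M_1,\ldots,M_l$ are disjoint open subsets of $M$, then $\beta_j(M)\geq\sum_t\beta_j(M_t)$.
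\item We have $\beta_*(M\times M')\geq\beta_*(M)\,\beta_*(M')$.
\item If $M$ is compact and $A\subset M$ is a closed submanifold, then $\beta_j(M\setminus A)\geq b_j(M)-2b_*(A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Intersection numbers are preserved by open inclusions, and cycles in disjoint open sets have intersection number zero. So the union of dual systems in the $M_t$ gives dual systems in $M$. This proves (1). For (2), take cross products of dual systems.

For (3), duality gives $H_j(M,M\setminus A)\simeq H^{e-j}(A)$. So the image of $H_j(M\setminus A)$ in $H_j(M)$ has codimension at most $b_*(A)$, and the same holds in degree $e-j$. Restricting the perfect pairing of $M$ to these two subspaces lowers its rank by at most $2b_*(A)$.
\end{proof}

For a smooth map $f$ from an open subset of $\R^p$ to $\R^r$, denote by $M_f$ the set of zeros of $f$ at which $df$ is surjective. It is a manifold of dimension $p-r$. If $f$ is polynomial, then $M_f$ is semi-algebraic and hence has finite Betti numbers.

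\begin{lemma}\label{l:stable}
Let $f:\R^p\to\R^r$ be a polynomial map. There are a bounded open set $W\subset\R^p$ and $\varepsilon>0$ such that every smooth map $\tilde f:W\to\R^r$ with $\|\tilde f-f\|_{C^1(W)}<\varepsilon$ satisfies $\beta_j(M_{\tilde f})\geq\beta_j(M_f)$ for all $j$.
\end{lemma}

\begin{proof}
Finitely many classes are needed to realize all the $\beta_j(M_f)$, and they have compactly supported representatives. So there is a relatively compact open set $M'\subset M_f$ with $\beta_j(M')=\beta_j(M_f)$ for all $j$.

Along $M_f$, the map $f$ is a submersion. Using a tubular neighborhood, we can therefore identify a neighborhood $W$ of $M'$ with $M'\times B$, where $B\subset\R^r$ is a small ball centered at $0$, in such a way that $f$ becomes the projection onto $B$. The identification can be chosen to extend smoothly past the closure. If $\tilde f$ is $C^1$-close to $f$, it has exactly one zero on each slice $\{x\}\times B$, and its differential along the slice is invertible there. So $M_{\tilde f}$ is a graph over $M'$, and is diffeomorphic to $M'$.
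\end{proof}

\subsection{Model polynomials}

The only existence result that we import is the following.

\begin{theorem}[Itenberg--Viro \cite{IV}]\label{t:IV}
For every $p\geq1$, there is a sequence of smooth real hypersurfaces $V_m\subset\P^p$ of degree $m$ such that $b_j(\R V_m)=h^{j,p-1-j}(V_m)+O(m^{p-1})$ for all $j$. In particular, $b_*(\R V_m)=m^p+O(m^{p-1})$.
\end{theorem}

For a real homogeneous polynomial $P(y_1,y_2,\ldots)$ in at least $p+1$ variables, define a polynomial on $\R^p$ by
$$P^{[p]}(u_1,\ldots,u_p):=P(u_1,\ldots,u_p,1,0,\ldots,0).$$

\begin{lemma}\label{l:affine}
Let $V\subset\P^p$ be a smooth real hypersurface of degree $m$. In suitable real homogeneous coordinates, its equation $G$ satisfies
$$\beta_j(M_{G^{[p]}})\geq b_j(\R V)-Cm^{p-1}\quad\text{for all } j,$$
where $C$ depends only on $p$.
\end{lemma}

\begin{proof}
By (B), we can choose the coordinates so that $V$ is transverse to the hyperplane $\{y_{p+1}=0\}$. Let $A$ be the real locus of their intersection, which is empty if $p=1$. By \eqref{e:smith} and Lemma \ref{l:complex}, we have $b_*(A)=O(m^{p-1})$. Since $M_{G^{[p]}}=\R V\setminus A$, Lemma \ref{l:beta}(3) gives the result.
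\end{proof}

For complete intersections, we need a single polynomial which is nearly maximal on each subspace of a flag.

\begin{lemma}\label{l:model}
There is a constant $C_0$, depending only on $n$, with the following property. For every $m\geq2$, there is a real homogeneous polynomial $P(y_1,\ldots,y_{n+1})$ of degree $m$ such that
$$\beta_*(M_{P^{[p]}})\geq m^p\,(1-C_0/m)\quad\text{for all } 1\leq p\leq n.$$
\end{lemma}

\begin{proof}
Theorem \ref{t:IV} and Lemma \ref{l:affine} give homogeneous polynomials $G_p(y_1,\ldots,y_{p+1})$ of degree $m-1$ with $\beta_*(M_{G_p^{[p]}})\geq m^p(1-C_0/m)$. Put $Q_0:=y_1^m$ and define inductively
$$Q_p(y_1,\ldots,y_{p+1}):=y_{p+1}\,G_p(y_1,\ldots,y_{p+1})+\varepsilon_p\,Q_{p-1}(y_1,\ldots,y_p).$$
For $\varepsilon_p>0$ small enough, Lemma \ref{l:stable} shows that $Q_p^{[p]}=G_p^{[p]}+\varepsilon_pQ_{p-1}$ satisfies the same lower bound as $G_p^{[p]}$. Take $P:=Q_n$. Then $P^{[p]}=\varepsilon_{p+1}\cdots\varepsilon_n\,Q_p^{[p]}$, and the lemma follows.
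\end{proof}

%%%%%%%%%%%%%%%%%%

\section{Totally real divisors on compact Riemann surfaces}\label{s:curve}

The following notion keeps track of the position of the zeros.

\begin{definition}
A \textit{profile} on $\R X$ is a family $\oU=(U_t,\lambda_t)_{1\leq t\leq l}$ with $l\geq1$, where the $U_t$ are disjoint non-empty open subsets of $\R X$ and the $\lambda_t$ are positive numbers with $\sum_t\lambda_t<1$. A non-empty finite set $\Sigma$ is \textit{$\oU$-distributed} if it is contained in $\R X$ and
$$\#(\Sigma\cap U_t)\geq\lambda_t\,\#\Sigma\quad\text{for all } t.$$
\end{definition}

Such a set meets every $U_t$. The property is preserved by disjoint unions, and by small displacements of the points inside $\R X$.

In this section, $Y$ is a compact connected Riemann surface of genus $g$ with a real structure $c$ such that $\R Y\neq\varnothing$.

\begin{proposition}\label{p:curve}
Let $\oL$ be a real line bundle of positive degree on $Y$, let $S\subset\R Y$ be a finite set, and let $\oU$ be a profile on $\R Y$. For every large enough $k$, there is a real section of $\oL^k$ with only simple zeros, whose zero set is $\oU$-distributed and contains $S$.
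\end{proposition}

The proof uses two lemmas. The first one deals with the connected components of the real part of the Jacobian, and the second one with its identity component.

\subsection{Real part of the Jacobian}

Write $[E]\in\Pic(Y)$ for the class of a divisor $E$. The map $[E]\mapsto[c(E)]$ is an anti-holomorphic involution of the complex torus $\Pic^0(Y)$ and a group automorphism. Its fixed points form a compact Lie group of real dimension $g$. Let $J_0$ be the identity component of this group, which is a real torus. Fix $p_\star\in\R Y$ and define the subgroup
$$H:=J_0+\Z\,[2p_\star]\subset\Pic(Y).$$
The elements of $H$ have even degree, and those of degree $0$ are exactly the elements of $J_0$.

\begin{lemma}\label{l:component}
Let $R\subset\R Y$ contain exactly one point of each connected component of $\R Y$.
\begin{enumerate}
\item If a divisor is supported by $\R Y$ and has even degree on each component of $\R Y$, then its class belongs to $H$.
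\item For every $c$-invariant divisor $E$, there is a subset $R'\subset R$ such that $[E-R']\in H$.
\end{enumerate}
\end{lemma}

\begin{proof}
The continuous map $x\mapsto[x+c(x)-2p_\star]$ sends the connected space $Y$ to the fixed group and vanishes at $p_\star$. So it takes values in $J_0$. Hence $[x+c(x)]\in H$ for all $x\in Y$, and in particular $[2a]\in H$ for all $a\in\R Y$. In the same way, $[a-a']\in J_0$ whenever $a$ and $a'$ lie in the same component of $\R Y$. This gives (1).

A $c$-invariant divisor is an integral combination of real points and pairs $x+c(x)$. So (2) holds with $R'$ the set of points of $R$ on whose component $E$ has odd degree.
\end{proof}

\subsection{Correction by small displacements}

The next lemma is a real version of the argument in \cite[Lemma 5.7]{DGW}.

\begin{lemma}\label{l:cover}
Let $I\subset\R Y$ be an open arc. There are points $a_1,\ldots,a_g\in I$, a compact set $K\subset I$ and an integer $q$ such that every element of $J_0$ can be written as
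$$[E-q(a_1+\cdots+a_g)],$$
where $E$ consists of $qg$ distinct points of $K$.
\end{lemma}

\begin{proof}
We may assume $g\geq1$. A non-zero holomorphic $1$-form has finitely many zeros. So we can choose successively distinct points $a_1,\ldots,a_g\in I$ such that no non-zero holomorphic $1$-form vanishes at all of them. This means that the Abel--Jacobi map
$$\Phi(y_1,\ldots,y_g):=\Big[\sum_{i=1}^g(y_i-a_i)\Big]$$
has an invertible differential at $(a_1,\ldots,a_g)$. Since $\dim_\R J_0=g$, there are disjoint open arcs $B_i\ni a_i$, relatively compact in $I$, such that $\Phi$ is a diffeomorphism from $B:=B_1\times\cdots\times B_g$ onto a neighborhood of $0$ in $J_0$. Let $K$ be the union of the closures of the $B_i$.

Identify $J_0$ with $\R^g/\Z^g$. Each $\xi\in J_0$ has a representative $w\in[0,1]^g$. Fix $q\geq3$ so large that the image of $[0,1/q]^g$ lies in $\Phi(B)$. Then $\xi$ is the sum of $q$ copies of the image of $w/q$. Therefore the submersion
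$$\Psi:B^q\longrightarrow J_0,\qquad\Psi(y^1,\ldots,y^q):=\Phi(y^1)+\cdots+\Phi(y^q),$$
is surjective.

It remains to find a point of the manifold $\Psi^{-1}(\xi)$ whose $qg$ coordinates are distinct. As the $B_i$ are disjoint, coincidences occur only on the finitely many hypersurfaces $\Delta=\{y_i^s=y_i^{s'}\}$ with $s\neq s'$. Since $q\geq3$, one of the blocks $y^{s''}$ does not appear in the equation of $\Delta$. So the restriction of $\Psi$ to $\Delta$ is still a submersion, and $\Delta\cap\Psi^{-1}(\xi)$ has codimension $1$ in $\Psi^{-1}(\xi)$. These intersections cannot cover $\Psi^{-1}(\xi)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:curve}]
Let $e$ be the degree of $\oL$. Choose $R$ as in Lemma \ref{l:component} and disjoint from $S$. Choose open arcs $I_t\subset U_t$ disjoint from $S\cup R$. Let $a_1,\ldots,a_g$, $K$ and $q$ be given by Lemma \ref{l:cover} for the arc $I_1$. None of these data depends on $k$.

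For $k$ large, $\oL^k$ has a non-zero real section, whose divisor is $c$-invariant. By Lemma \ref{l:component}(2), there is $R_k\subset R$ such that $T_k:=S\cup R_k$ satisfies
$$[\oL^k]-[T_k]\in H.$$
In particular, $ke-\#T_k$ is even. The number $\#T_k$ is bounded and $\sum_t\lambda_t<1$. So for $k$ large, we can find even integers $N_t$ with
$$\sum_tN_t=ke-\#T_k,\qquad N_t\geq\lambda_tke,\qquad N_1\geq qg.$$
Let $A$ be a set consisting of $N_1-qg$ points of $I_1\setminus K$ and of $N_t$ points of $I_t$ for each $t\geq2$. The divisor $A+q\sum_ia_i$ has even degree on each arc $I_t$. By Lemma \ref{l:component}(1), the class
$$\xi:=[\oL^k]-\Big[T_k+A+q\sum_ia_i\Big]$$
belongs to $H$. It has degree $0$, so it lies in $J_0$. By Lemma \ref{l:cover}, we have $\xi=[E-q\sum_ia_i]$ for a set $E$ of $qg$ distinct points of $K$.

Hence $T_k+A+E$ is the divisor of a section $s$ of $\oL^k$. This divisor consists of $ke$ distinct real points, contains $S$, and has at least $N_t$ points in $U_t$. Finally, $s$ and $\overline s$ have the same divisor, so they are proportional. A non-zero multiple of $s$ is therefore real.
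\end{proof}

%%%%%%%%%%%%%%%%%%

\section{Totally real arrangements and proof of Theorem \ref{t:main-3}}\label{s:arrangement}

We return to the manifold $X$ and fix a profile $\oU$ on $\R X$. The following statement contains Theorem \ref{t:main-3}, as one sees by taking the profile $(\R X,1/2)$.

\begin{proposition}\label{p:bezout}
Let $\oL_1,\ldots,\oL_N$ be real ample line bundles on $X$, with $N\geq n$. Whenever $k_1,\ldots,k_N$ are all large enough, there are real sections $\sigma_j$ of $\oL_j^{k_j}$, in general position, such that the common zero set of any $n$ of them is $\oU$-distributed.
\end{proposition}

We first prove a version in which each degree must be large with respect to the previous choices. For a family of sections $(F_j)$ and a set of indices $I$, denote by $X_I$ the common zero set of the $F_j$ with $j\in I$, with $X_\varnothing:=X$.

\begin{definition}\label{d:arrangement}
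A \textit{totally real arrangement} is a finite family of at least $n-1$ real sections of real ample line bundles, in general position, such that
\begin{enumerate}
\item for $\#I=n-1$, the curve $X_I$ meets every $U_t$;
\item for $\#I=n$, the finite set $X_I$ is $\oU$-distributed.
\end{enumerate}
\end{definition}

\begin{lemma}\label{l:start}
There is a totally real arrangement with $n-1$ members.
\end{lemma}

\begin{proof}
If $n=1$, take the empty family. Otherwise, choose a point $x_t$ in each $U_t$. A high power of $\oL_1$ is very ample and its sections realize arbitrary $1$-jets at these points. Replacing a section $s$ by $(s+\overline s)/2$, we see that real sections realize arbitrary real $1$-jets. So there are $n-1$ real sections which vanish at each $x_t$ with independent differentials. By (B), a small real perturbation puts them in general position. By the implicit function theorem on $\R X$, they still have a common zero in each $U_t$. Condition (2) is empty.
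\end{proof}

\begin{lemma}\label{l:extend}
Let $(F_j)$ be a totally real arrangement and let $\oL$ be a real ample line bundle. For every large enough $k$, one can add a real section of $\oL^k$ to $(F_j)$ so that the new family is a totally real arrangement.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the union of the curves $X_I$ with $\#I=n-1$, with its reduced structure. Let $S$ be the union of the finite sets $X_I$ with $\#I=n$. By Definition \ref{d:arrangement}(2), all the points of $S$ are real. Two distinct curves $X_I$ can meet only in $S$. At a point of $S$, exactly $n$ of the $F_j$ vanish. They give local coordinates in which $\Gamma$ is the union of the coordinate axes.

Each curve $X_I$ is smooth, real, and connected by Lemma \ref{l:complex}. By Definition \ref{d:arrangement}(1), the family $(U_t\cap X_I,\lambda_t)_t$ is a profile on $\R X_I$. For $k$ large, Proposition \ref{p:curve} gives a real section $f_I$ of $\oL^k$ over $X_I$ with only simple zeros, whose zero set is $\oU$-distributed and contains $S\cap X_I$.

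The $f_I$ define a holomorphic section of $\oL^k$ over $\Gamma$. This only has to be checked at the points of $S$. There, holomorphic functions $f_i(z_i)$ on the coordinate axes which vanish at the origin are the restrictions of the single function $\sum_if_i(z_i)$.

The curve $\Gamma$ does not depend on $k$. By Serre's vanishing theorem, for $k$ large every section of $\oL^k$ over $\Gamma$ extends to $X$. Averaging an extension with its conjugate, we get a real section $\widetilde F$ of $\oL^k$ whose restriction to each $X_I$ is $f_I$. We may also assume that $\oL^k$ is very ample. By (B), there is a real section $F$, as close to $\widetilde F$ as we wish, such that the enlarged family is in general position. By (P), the set $X_I\cap\{F=0\}$ is $\oU$-distributed for every $I$ with $\#I=n-1$. So the enlarged family satisfies (2).

The new curves have the form $X_{I'}\cap\{F=0\}$ with $\#I'=n-2$. The original family has at least $n-1$ members, so $I'$ is contained in some $I$ with $\#I=n-1$. The new curve then contains $X_I\cap\{F=0\}$, which meets every $U_t$. This gives (1).
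\end{proof}

\begin{proof}[Proof of Proposition \ref{p:bezout}]
Start with Lemma \ref{l:start} and apply Lemma \ref{l:extend} $2N$ times. We obtain a totally real arrangement which contains, for each $j$, two distinct members $F'_j$ and $F''_j$ that are sections of very ample powers $\oL_j^{k'_j}$ and $\oL_j^{k''_j}$. Since Lemma \ref{l:extend} holds for every large $k$, we can choose $k'_j$ and $k''_j$ coprime.

Any integer $k_j\geq k'_jk''_j$ can be written as $a'_jk'_j+a''_jk''_j$ with integers $a'_j,a''_j\geq0$. Choose $a'_j$ real sections very close to $F'_j$ and $a''_j$ real sections very close to $F''_j$. Let $\tilde\sigma_j$ be their product, which is a real section of $\oL_j^{k_j}$. By (B), we may assume that the family of all the factors of all the $\tilde\sigma_j$ is in general position.

Fix a set $I$ of $n$ indices. The common zero set of the $\tilde\sigma_j$ with $j\in I$ is the union, over all choices of one factor in each of them, of the common zero sets of the chosen factors. The chosen factors are close to $n$ distinct members of the arrangement. So by (P), each of these sets is $\oU$-distributed. No $n+1$ factors have a common zero. Hence these sets are disjoint, and at each of their points exactly one factor of each $\tilde\sigma_j$ with $j\in I$ vanishes. It follows that $(\tilde\sigma_j)_{j\in I}$ vanishes transversally and has a $\oU$-distributed zero set.

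By (B) and (P), a small real perturbation $(\sigma_j)$ of $(\tilde\sigma_j)$ is in general position and keeps this property.
\end{proof}

%%%%%%%%%%%%%%%%%%

\section{Proof of Theorems \ref{t:main-1} and \ref{t:main-2}}\label{s:proof}

Fix real ample line bundles $\oL_1,\ldots,\oL_r$ and a profile $\oU$ on $\R X$. We apply Proposition \ref{p:bezout} to the list in which each $\oL_i$ is repeated $n+1$ times. This gives an integer $k$ and real sections
$$\sigma_{i,j}\in H^0(X,\oL_i^k),\qquad1\leq i\leq r,\quad1\leq j\leq n+1,$$
in general position, any $n$ of which have a $\oU$-distributed common zero set. We take $k$ so large that $\oL_i^e$ is very ample for all $i$ and all $e\geq k$. These data stay fixed when the degrees $d_i$ grow.

For $\bn\in\oN$, define
$$\Sigma_\bn:=\big\{\sigma_{i,j}=0\ \text{ for all }1\leq i\leq r\text{ and }1\leq j\leq n_i\big\}.$$
This is a $\oU$-distributed set, and by B\'ezout's theorem,
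\begin{equation}\label{e:count}
\#\Sigma_\bn=k^nv_\bn.
\end{equation}
No other $\sigma_{i,j}$ vanishes on $\Sigma_\bn$. In particular, the sets $\Sigma_\bn$ are pairwise disjoint. Denote their union by $\Sigma$.

The next proposition places a copy of a model at every point of $\Sigma$, using the same $r$ sections for all the points.

\begin{proposition}\label{p:insert}
For $1\leq i\leq r$, let $P_i(y_1,\ldots,y_{n+1})$ be a real homogeneous polynomial of degree $m_i\geq1$, and let $d_i\geq k(m_i+1)$. There are a smooth real complete intersection $Z$ of type $(\oL_1^{d_1},\ldots,\oL_r^{d_r})$ and disjoint open neighborhoods $\Omega_a\subset\R X$ of the points $a\in\Sigma$ such that $\Omega_a\subset U_t$ whenever $a\in U_t$, and
$$\beta_j(Z\cap\Omega_a)\geq\beta_j\big(M_{P_1^{[n_1]}}\times\cdots\times M_{P_r^{[n_r]}}\big)$$
for all $j$, all $\bn\in\oN$ and all $a\in\Sigma_\bn$.
\end{proposition}

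\begin{proof}
Since $d_i-km_i\geq k$, there is a real section $\tau_i$ of $\oL_i^{d_i-km_i}$ which has no zero on $\Sigma$. For $\delta>0$, define the real section
$$s_i^\delta:=\tau_i\cdot P_i\big(\sigma_{i,1},\,\delta\sigma_{i,2},\,\delta^2\sigma_{i,3},\ldots,\delta^n\sigma_{i,n+1}\big)\in H^0(X,\oL_i^{d_i}).$$

Fix $\bn\in\oN$ and $a\in\Sigma_\bn$. Near $a$, the sections $\tau_i$ and $\sigma_{i,n_i+1}$ do not vanish, and the quotients
$$w_{i,j}:=\sigma_{i,j}/\sigma_{i,n_i+1},\qquad1\leq j\leq n+1,$$
are smooth real functions on $\R X$. By transversality, the $n$ functions $w_{i,j}$ with $j\leq n_i$ are coordinates centered at $a$ on a neighborhood $\Omega_a$. We take these neighborhoods disjoint, and contained in $U_t$ when $a\in U_t$. Introduce the rescaled coordinates
$$u_{i,j}:=\delta^{\,j-1-n_i}\,w_{i,j},\qquad1\leq i\leq r,\quad1\leq j\leq n_i.$$
All the exponents here are negative. So as $\delta\to0$, any bounded set in the $u$-space $\R^n$ corresponds to a subset of $\Omega_a$ which shrinks to $a$. By homogeneity,
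\begin{equation}\label{e:rescale}
\frac{s_i^\delta}{\tau_i\,(\delta^{n_i}\sigma_{i,n_i+1})^{m_i}}=P_i\big(u_{i,1},\ldots,u_{i,n_i},\,1,\,\delta\,w_{i,n_i+2},\ldots,\delta^{n-n_i}w_{i,n+1}\big).
\end{equation}
Viewed as functions of $u$, the $w_{i,j}$ are bounded in $C^1$ on bounded sets, uniformly for small $\delta$. Hence the map to $\R^r$ with components \eqref{e:rescale} converges in $C^1$ on bounded sets to the polynomial map
$$f_\bn(u):=\big(P_i^{[n_i]}(u_{i,1},\ldots,u_{i,n_i})\big)_{1\leq i\leq r}.$$
The components of $f_\bn$ depend on disjoint groups of variables, so
$$M_{f_\bn}=M_{P_1^{[n_1]}}\times\cdots\times M_{P_r^{[n_r]}}.$$

Let $W_\bn$ and $\varepsilon_\bn$ be given by Lemma \ref{l:stable} for $f_\bn$. As $\Sigma$ is finite, we can fix one $\delta>0$ such that, for all $\bn$ and all $a\in\Sigma_\bn$, the set $W_\bn$ corresponds to a relatively compact subset of $\Omega_a$ and the map \eqref{e:rescale} is within $\varepsilon_\bn/2$ of $f_\bn$ in $C^1(W_\bn)$.

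By (B), we can replace the $s_i^\delta$ by real sections $s_i$ in general position, so close that the corresponding quotients are still within $\varepsilon_\bn$ of $f_\bn$. Let $Z$ be the common zero set of the $s_i$. The zero set of these quotients in $W_\bn$ is an open subset of $Z\cap\Omega_a$. The required inequality now follows from Lemmas \ref{l:stable} and \ref{l:beta}(1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main-1}]
Let the $d_i$ be large and put $m_i:=\lfloor d_i/k\rfloor-1$. Then $k(m_i+1)\leq d_i$ and $km_i\geq d_i-2k$. Let $P_i$ be the polynomial of degree $m_i$ from Lemma \ref{l:model}, and let $Z$ be given by Proposition \ref{p:insert}. By Lemma \ref{l:beta}(2), for $a\in\Sigma_\bn$ we have
$$\beta_*(Z\cap\Omega_a)\geq\prod_{i=1}^rm_i^{n_i}\Big(1-\frac{C_0}{m_i}\Big)\geq\Big(1-\frac{C}{d_{\min}}\Big)\,k^{-n}\,\bd^\bn.$$
We sum over all $a\in\Sigma$. Lemma \ref{l:beta}(1) and \eqref{e:count} give
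$$b_*(\R Z)\geq\Big(1-\frac{C}{d_{\min}}\Big)\sum_{\bn\in\oN}v_\bn\,\bd^\bn=\Big(1-\frac{C}{d_{\min}}\Big)\Lambda(\bd).$$
By Lemma \ref{l:complex}, this proves the first assertion. For $r=1$ we have $\Lambda(d)=vd^n$, and the second assertion follows from Lemma \ref{l:complex} and \eqref{e:smith}.
\end{proof}

Each $\Sigma_\bn$ is $\oU$-distributed. So if in the last proof we sum only over the points $a\in\Sigma\cap U_t$, we get
\begin{equation}\label{e:local}
\beta_*(Z\cap U_t)\geq\lambda_t\Big(1-\frac{C}{d_{\min}}\Big)\Lambda(\bd)\quad\text{for all }t,
\end{equation}
where $C$ may depend on the profile.

\begin{proof}[Proof of Theorem \ref{t:main-2}]
We take $r=1$ and $\oL_1=\oL$.

\smallskip

(1) Fix a Riemannian metric on $\R X$. For each integer $\ell\geq3$, choose finitely many disjoint open sets $U_t^\ell$ of diameter less than $1/\ell$ and of positive $\mu$-measure, whose union has full measure. Such sets are obtained from a finite cover by small balls with $\mu$-negligible boundaries. Consider the profile with weights $\lambda_t:=(1-1/\ell)\,\mu(U_t^\ell)$. By \eqref{e:local}, for every large enough $d$ there is a smooth real hypersurface $Z_d^\ell\in|\oL^d|$ with
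$$\beta_*(Z_d^\ell\cap U_t^\ell)\geq(1-2/\ell)\,\mu(U_t^\ell)\,vd^n\quad\text{for all }t.$$
Put $Z_d:=Z_d^{\ell(d)}$, where $\ell(d)$ tends to infinity slowly enough.

Let $U\subset\R X$ be open and $K\subset U$ compact. For $\ell$ large, the sets $U_t^\ell$ which meet $K$ are contained in $U$, and their total measure is at least $\mu(K)$. Using Lemma \ref{l:beta}(1) and taking the supremum over $K$, we obtain
\begin{equation}\label{e:liminf}
\liminf_{d\to\infty}\frac{\beta_*(Z_d\cap U)}{vd^n}\geq\mu(U).
\end{equation}
The case $U=\R X$ shows that the sequence is asymptotically maximal. Now suppose that the boundary of $U$ is $\mu$-negligible, and put $U':=\R X\setminus\overline U$. Then $\mu(U)+\mu(U')=1$. On the other hand, by Lemma \ref{l:beta}(1), \eqref{e:smith} and Lemma \ref{l:complex},
$$\beta_*(Z_d\cap U)+\beta_*(Z_d\cap U')\leq b_*(\R Z_d)\leq vd^n+O(d^{n-1}).$$
Applying \eqref{e:liminf} to both $U$ and $U'$ gives the required limit.

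\smallskip

(2) Fix any profile and the corresponding integer $k$. Let $P_1$ be the equation of $V$ in the coordinates given by Lemma \ref{l:affine}, and let $Z$ be given by Proposition \ref{p:insert}. The set $\Sigma$ has $vk^n$ points by \eqref{e:count}. So Lemma \ref{l:beta}(1) yields
$$b_j(\R Z)\geq vk^n\,\beta_j(M_{P_1^{[n]}})\geq vk^n\,b_j(\R V)-Cm^{n-1}$$
for all $j$, as required.
\end{proof}

\begin{remark}
By the Lefschetz and Hirzebruch--Riemann--Roch theorems, a smooth hypersurface $Z_d\in|\oL^d|$ satisfies $h^{j,n-1-j}(Z_d)=\kappa_jvd^n+O(d^{n-1})$. Here the $\kappa_j$ depend only on $n$ and $j$, and their sum is $1$. Apply Theorem \ref{t:main-2}(2) to the hypersurfaces of Theorem \ref{t:IV}, with $m=\lfloor d/k\rfloor-1$. We get $b_j(\R Z_d)\geq\kappa_jvd^n-O(d^{n-1})$ for all $j$. By \eqref{e:smith}, the reverse inequalities hold too. So in every $X$ there are smooth real hypersurfaces with
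$$b_j(\R Z_d)=h^{j,n-1-j}(Z_d)+O(d^{n-1})\quad\text{for all }j.$$
\end{remark}

%%%%%%%%%%%%%%%%%%

\section{Examples on the product of a curve and a projective space}\label{s:example}

We now show that the error term in Theorem \ref{t:main-1} is optimal. We use the classical refinement of \eqref{e:smith} known as the Borel--Swan inequality, see \cite{DK}: for a real projective manifold $Z$,
\begin{equation}\label{e:swan}
b_*(\R Z)\leq b_*(Z)-2\rank\big(1+c_*:H_*(Z)\to H_*(Z)\big).
\end{equation}

\begin{lemma}\label{l:deficiency}
If $W\subset Z$ is open and $W\cap c(W)=\varnothing$, then $b_*(Z)-b_*(\R Z)\geq2\beta_*(W)$.
\end{lemma}

\begin{proof}
Take dual systems $(\alpha_i)$ and $(\alpha'_i)$ in $W$. The classes $c_*\alpha_i$ are supported in $c(W)$, so they have zero intersection with the $\alpha'_{i'}$. Therefore $(\alpha_i+c_*\alpha_i)\cdot\alpha'_{i'}=\alpha_i\cdot\alpha'_{i'}$, and the classes $\alpha_i+c_*\alpha_i$ are linearly independent. Doing this in every degree gives $\rank(1+c_*)\geq\beta_*(W)$. We conclude by \eqref{e:swan}.
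\end{proof}

Let $Y$ be the smooth projective real curve with affine equation $y^2=1+x^{10}$. It has real points. The open set $Y^+:=\{\mathrm{Im}\,x>0\}$ is disjoint from its conjugate. It is a double cover of the upper half-plane branched at five points, so it is a surface of genus $2$ with one end.

\begin{proposition}\label{p:example}
Let $1\leq r<n$, let $X=Y\times\P^{n-1}$, and let $\oL$ be any real ample line bundle on $X$. For $d$ large enough, every smooth real complete intersection $Z$ of $r$ sections of $\oL^d$ satisfies
$$b_*(Z)-b_*(\R Z)\geq d^{n-1}.$$
\end{proposition}

\begin{proof}
The projection $\pi:Z\to Y$ has finitely many critical values. The restriction of $\oL$ to each $\{y\}\times\P^{n-1}$ is $\mathcal O(e)$ for some $e\geq1$. So a regular fiber $F$ of $\pi$ is a smooth complete intersection of $r$ hypersurfaces of degree $ed$ in $\P^{n-1}$. By Lemma \ref{l:complex}, both $b_*(F)$ and $|\chi(F)|$ are equal to
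$$\binom{n-2}{r-1}(ed)^{n-1}+O(d^{n-2}).$$

Any finite subset of $Y^+$ can be pushed into a neighborhood of the end by a diffeomorphism of $Y^+$. So there is a compact subsurface $T\subset Y^+$ of genus $2$, with one boundary circle, which contains no critical value of $\pi$. The compact manifold with boundary $W:=\pi^{-1}(T)$ is a fiber bundle over $T$ with fiber $F$. Since $\chi(T)=-3$, we have
$$b_*(W)\geq|\chi(W)|=3\,|\chi(F)|.$$
Its boundary fibers over a circle, so the Wang sequence gives $b_*(\partial W)\leq2b_*(F)$.

By Lefschetz duality, the kernel of the intersection form on $H_*(W)$ is the kernel of the map $H_*(W)\to H_*(W,\partial W)$, which is the image of $H_*(\partial W)$. The interior $W^\circ$ therefore satisfies
$$\beta_*(W^\circ)\geq b_*(W)-b_*(\partial W)\geq3\,|\chi(F)|-2\,b_*(F)\geq d^{n-1}-O(d^{n-2}).$$
As $W^\circ$ lies over $Y^+$, it is disjoint from its conjugate. Lemma \ref{l:deficiency} gives $b_*(Z)-b_*(\R Z)\geq2d^{n-1}-O(d^{n-2})$, which completes the proof.
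\end{proof}

In these examples $b_*(Z)$ has order $d^n$. Together with Theorem \ref{t:main-1}, this shows that the smallest possible value of $b_*(Z)-b_*(\R Z)$ has order exactly $d^{n-1}$.

\medskip

\end{document}
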